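\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\diag}{\operatorname{diag}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}

\begin{document}
\title[The equivariant index of nearly Kähler manifolds]{The equivariant index of cohomogeneity one nearly Kähler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the $\SU(2)^2$-invariant parts of the Hitchin index and the Einstein co-index for both inhomogeneous nearly Kähler manifolds of Foscolo and Haskins. In each case the Laplacian on invariant coclosed primitive $(1,1)$-forms has a single eigenvalue in $[0,12]$, and it lies in $(0,2)$. Hence both manifolds have positive Hitchin index, and the Einstein co-index is at least five on $S^3\times S^3$ and at least three on $S^6$.

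The same comparison arguments prove the conjecture of Foscolo and Haskins that these are the only inhomogeneous closed simply connected nearly Kähler six-manifolds of cohomogeneity one.
\end{abstract}
\maketitle

\section{Introduction}
A nearly Kähler structure on a closed six-manifold $M$ is an $\SU(3)$-structure $(\omega,\rho)$ with
$$d\omega=3\rho\;,\qquad d^*\rho=4\omega\;.$$
The cone over $M$ then has holonomy in $G_2$, and $M$ is Einstein with constant $5$. Write $\Omega^2_8$ for the primitive $(1,1)$-forms, and set
$$\E(\nu)=\{\beta\in\Omega^2_8 \mid d^*\beta=0,\ \Delta\beta=\nu\beta\}\;.$$
These spaces govern two Morse-type indices. The \emph{Hitchin index}, defined by Solé-Farré \cite{SFa}, equals $\sum_{0<\nu<12}\dim\E(\nu)$. The \emph{Einstein co-index} is the number of eigenvalues below $10$ of the Lichnerowicz Laplacian on transverse traceless tensors. By Schwahn \cite[Lemmas 3.1 \& 3.2]{Sch22}, it equals
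\begin{equation}\label{coindex}
b_2+b_3+3\sum_{0<\nu<2}\dim\E(\nu)+2\sum_{2\le\nu<6}\dim\E(\nu)+\sum_{6\le\nu<12}\dim\E(\nu)\;.
\end{equation}
If $M$ is not the round sphere, its infinitesimal nearly Kähler deformations are parametrised by $\E(12)$ \cite{MNS08}, and its infinitesimal Einstein deformations by $\E(2)\oplus\E(6)\oplus\E(12)$ \cite{MS11,Sch22}.

The known simply connected examples are the homogeneous $S^6$, $S^3\times S^3$, $\CP^3$ and $\SU(3)/T^2$, and the inhomogeneous structures on $S^6$ and $S^3\times S^3$ found by Foscolo and Haskins \cite{FH17}. The group $G=\SU(2)^2$ acts on the last two with cohomogeneity one. The homogeneous examples have Hitchin index zero \cite{MS10,KL20}, and their co-indices are computed in \cite{Sch22}.

For the inhomogeneous $S^3\times S^3$, Solé-Farré \cite{SFb} found a $G$-invariant eigenform with $\nu\in(0,6)$. This gives Hitchin index at least one and co-index at least four. That paper leaves open the case of $S^6$ and the existence of further invariant eigenforms. The general bound $b_2+b_3$ on the co-index \cite{SWW20} says nothing about $S^6$, and we know of no earlier positive lower bound for either of its indices. We prove
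\begin{theorem*}[Thm.~\ref{main}]
Let $M$ be the inhomogeneous nearly Kähler $S^3\times S^3$ or $S^6$. The space $\bigoplus_{0\le\nu\le12}\E(\nu)^G$ is one-dimensional, and its eigenvalue lies in $(0,2)$. Consequently:
\begin{enumerate}[label=(\roman*)]
\item both manifolds have Hitchin index at least one;
\item the Einstein co-index is at least five on $S^3\times S^3$ and at least three on $S^6$;
\item these bounds are the exact values of the $G$-invariant parts of the indices, and neither manifold has non-zero $G$-invariant infinitesimal nearly Kähler or Einstein deformations.
\end{enumerate}
\end{theorem*}
In particular, the round sphere is the only linearly stable Einstein metric among the six known examples.

The proof is organised around an integer $Z$, the number of zeros of one torsion component of the principal orbits. We show that $Z\le1$, and that at most $Z$ invariant eigenvalues lie in $[0,12]$. When $Z=1$ on $S^6$ or $S^3\times S^3$, we find one below $2$. It remains to see that the inhomogeneous examples have $Z=1$. For this we show that $Z$ and the singular orbits determine the structure. This also yields the following classification, conjectured on numerical evidence in \cite{FH17}.
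\begin{theorem*}[Thm.~\ref{classification}]
Up to isometry, there are exactly five closed simply connected nearly Kähler six-manifolds on which a compact group of automorphisms acts with cohomogeneity one: the homogeneous $S^6$, $S^3\times S^3$ and $\CP^3$, and one inhomogeneous structure on each of $S^6$ and $S^3\times S^3$.
\end{theorem*}

Several ingredients come from earlier work. The ODE form of the eigenvalue problem, and the observation that it degenerates at $\nu=6$, are due to Solé-Farré \cite{SFb}. From \cite{FH17}, which builds on \cite{Bohm98,PS10,PS12}, we take the two families of local solutions, their matching along maximal volume orbits, and the idea of applying Sturm comparison to the pair $(u_0,v_0)$ below. Our contribution is a sum of squares identity at $\nu=6$, a set of explicit barriers for the classical Prüfer angle, and the resulting uniqueness argument. No numerical computation is used. For the related question of the instability of Böhm's metrics, see \cite{GHP03,Ver26}.

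\section{Cohomogeneity one nearly Kähler structures}
From now on, $M$ is a closed simply connected nearly Kähler six-manifold of cohomogeneity one. By Podestà and Spiro \cite{PS10} (cf.\ \cite[\S3]{FH17}), we may assume that the group is $G$. Indeed, the only other case is an action of $\SU(3)$ on the round sphere, which also carries a $G$-action. The principal orbits are then $N_{1,1}=G/\triangle\U(1)$, and each of the two singular orbits is $S^2$ or $S^3$.

\subsection{The local equations}
The invariant $1$-forms and $2$-forms on $N_{1,1}$ are spanned by $\eta^{se}$ and $\omega^{se}_0,\dots,\omega^{se}_3$, where
$$d\eta^{se}=-2\omega_1^{se},\quad d\omega_0^{se}=0,\quad d\omega_2^{se}=3\eta^{se}\wedge\omega_3^{se},\quad d\omega_3^{se}=-3\eta^{se}\wedge\omega_2^{se}\;.$$
Let $e_0,e_1,e_2$ be the standard basis of $\R^{1,2}$, with $\langle e_0,e_0\rangle=-1$. For $c\in\R^{1,2}$ put $c\cdot\omega^{se}=\sum_{i=0}^2c_i\omega_i^{se}$. Denote the columns of $A\in\SO_0(1,2)$ by $w,x,y$, and let
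$$\N=\{A\in\SO_0(1,2)\mid x_2<0<y_1\}\;,\qquad \lambda=-x_2\;,\qquad\mu=\lambda y_1\;.$$
By \cite[\S2 \& Prop.~3.9]{FH17}, an invariant nearly Kähler structure on the product of an interval with $N_{1,1}$ is described by a curve $A(t)$ in $\N$. Explicitly, $\omega=\eta\wedge dt+\omega_1$ and $\rho=\eta\wedge\omega_2-dt\wedge\omega_3$, where
$$\eta=\lambda\eta^{se},\quad\omega_0=\mu\,w\cdot\omega^{se},\quad\omega_1=\mu\,x\cdot\omega^{se},\quad\omega_2=-\mu\,\omega_3^{se},\quad\omega_3=\mu\,y\cdot\omega^{se},$$
and the vectors $u=\mu x$ and $v=\lambda\mu y$ satisfy
\begin{equation}\label{FH}
u'=2\lambda e_1-\frac3\lambda v\;,\qquad v'=4\lambda u+3\mu e_2\;.
\end{equation}
The forms $\eta$ and $dt$ are orthonormal. The $\omega_i$ are mutually orthogonal forms on their common kernel, with $|\omega_i|^2=2$. The volume of an orbit is a constant multiple of $V=\lambda\mu^2$.

The system becomes polynomial in the variables
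$$p=\frac{w_1}{y_1}\;,\qquad q=\frac{w_2}{\lambda}\;,\qquad X=\frac{x_1}{y_1}\;,\qquad Y=\frac{y_2}{\lambda}\;.$$
\begin{lemma}
On $\N$ we have
\begin{gather}
Y-X=pq\;,\qquad 1+X^2-p^2=y_1^{-2}\;,\qquad 1+Y^2-q^2=\lambda^{-2}\;,\label{rel}\\
w_0=\mu(1+XY)\;,\qquad x_0=\mu(Yp-q)\;,\qquad y_0=\mu(p+Xq)\;.\label{row}
\end{gather}
Along a solution of \eqref{FH},
\begin{gather}
w'=-2px-3qy\;,\qquad x'=-2pw-y\;,\qquad y'=-3qw+x\;,\label{frame}\\
\mu'=2X\mu\;,\qquad(\lambda\mu)'=3Y\lambda\mu\;,\qquad V'=(2X+3Y)V\;,\label{scale}\\
x_0'=-2Xx_0-3y_0\;,\qquad y_0'=-3Yy_0+4x_0\;,\label{neq}
\end{gather}
and
\begin{equation}\label{poly}
\begin{aligned}
p'&=-3q(1-p^2)-3Xp\;,&\quad X'&=-1-X^2-2p^2+3Xpq\;,\\
q'&=2p(1-q^2)-4Yq\;,& Y'&=-1-Y^2-3q^2-2Ypq\;.
\end{aligned}
\end{equation}
\end{lemma}
\begin{proof}
In the frame $w,x,y$ we have
\begin{equation}\label{e12}
e_1=y_1(-pw+Xx+y)\;,\qquad e_2=\lambda(-qw-x+Yy)\;.
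\end{equation}
These vectors are orthonormal, which is \eqref{rel}. Equation \eqref{row} expresses the first row of $A$ through its cofactors. Substituting \eqref{e12} in \eqref{FH} gives
$$u'=\mu(-2pw+2Xx-y)\;,\qquad v'=\lambda\mu(-3qw+x+3Yy)\;,$$
and \eqref{frame} and \eqref{scale} follow by orthonormality. Equation \eqref{neq} is the $e_0$-component of \eqref{FH}. Finally, \eqref{poly} follows from \eqref{frame} and the quotient rule.
\end{proof}
The polynomial identities below are all checked using \eqref{poly} and $Y=X+pq$.

Equation \eqref{frame} defines a flow on $\N$, which is reversed by the involutions
$$\tau_1A=\diag(1,1,-1)\,A\,\diag(1,-1,1),\quad\tau_2A=\diag(1,-1,1)\,A\,\diag(1,1,-1).$$
Both preserve $\lambda$ and $\mu$, and change the signs of $X$ and $Y$. They send $(p,q)$ to $(p,-q)$ and $(-p,q)$, respectively.

\subsection{Nearly Kähler halves}
We use the following results of Foscolo and Haskins.
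\begin{theorem}[{\cite[Thms.~4.4 \& 4.5, Prop.~5.15, \S5 and Main Theorem]{FH17}}]\label{FHthm}
There are families $\Psi_a$ $(a>0)$ and $\Psi_b$ $(b>0)$ of solutions of \eqref{FH}, which close smoothly at $t=0$ on a singular orbit $S^2$ and $S^3$ respectively, such that:
\begin{enumerate}[label=(\roman*)]
\item Each member $\Psi_s$ of either family has a unique time $T_s$ with $V'(T_s)=0$.
\item The principal part $(0,T)\times N_{1,1}$ of $M$ is given, possibly after applying $\tau_1\tau_2$, by a member $\Psi$ of one of the families. Moreover, for $i=1$ or $i=2$, the solution $\widetilde\Psi(t)=\tau_i\Psi(T-t)$ also belongs to one of the families.
\item The homogeneous $\CP^3$ occurs in this way with singular orbits $(S^2,S^2)$. The round and an inhomogeneous $S^6$ occur with $(S^2,S^3)$. The homogeneous and an inhomogeneous $S^3\times S^3$ occur with $(S^3,S^3)$.
\end{enumerate}
\end{theorem}
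Following \cite{SFb}, we call these solutions \emph{halves}. We take each on its maximal interval of existence, and mark quantities computed on $\widetilde\Psi$ with a tilde. Appendix \ref{app} records their behaviour at $t=0$ and their smooth dependence on the parameter.

Our arguments compare the polar angles of the plane curves
$$\zeta=(p,q)\;,\qquad m=(2p,3q)\;,\qquad\bar w=(w_1,w_2)\;,\qquad n=(x_0,y_0)$$
along a half. By \eqref{poly}, the locus $\zeta=0$ is invariant, so $\zeta$ never vanishes. Since $|n|^2=|\bar w|^2=w_0^2-1$, neither do the other three curves.

For every curve $c$ that we consider, $\arg c$ denotes the continuous polar angle whose limit at $t=0$ is $0$ or $-\pi/2$ (see Lemma \ref{expansions}). The curves $\zeta$, $m$ and $\bar w$ always lie in the same quadrant, so their angles differ by less than $\pi/2$. By \eqref{rel} and \eqref{row}, $\det(\bar w,n)=(w_0-1)(\lambda+y_1)>0$. The angles of $\bar w$ and $n$ have the same initial value, so
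\begin{equation}\label{wn}
0<\arg n-\arg\bar w<\pi\;.
\end{equation}
\begin{lemma}[Comparison]\label{comp}
Let $c_1,c_2$ be nowhere vanishing plane curves with $\arg c_1<\arg c_2$ for small $t$. Call $t$ a contact time if $c_2(t)$ is a positive multiple of $c_1(t)$. Suppose that, for some positive function $\varrho$, the function $\varrho\det(c_1,c_2)$ is strictly increasing near each contact time. Then $\arg c_1<\arg c_2$ for all $t$.
\end{lemma}
\begin{proof}
At the first time of equality the determinant would vanish, and it would be positive immediately before.
\end{proof}

\subsection{Complete solutions}
Let $R=\diag(1,-1)$. Suppose that $c$ and $\tilde c$ are nowhere vanishing curves along $\Psi$ and $\widetilde\Psi$ with $\tilde c(T-t)=\pm Rc(t)$. Then
$$Z(c)=\frac1\pi\big(\arg c(t)+\arg\tilde c(T-t)\big)$$
is an integer independent of $t$. This applies to $\zeta$, $\bar w$ and $n$. We set $Z=Z(\zeta)$. Clearly $Z(\bar w)=Z$, so \eqref{wn} gives
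\begin{equation}\label{Zn}
Z(n)=Z+1\;.
\end{equation}
\begin{proposition}\label{Zbound}
The function $p$ has exactly $Z$ zeros in $(0,T)$, all simple. Moreover $Z\in\{0,1\}$, and $Z=1$ if both singular orbits are $S^2$.
\end{proposition}
\begin{proof}
We have $p'=-3q$ where $p=0$, and $q'=2p$ where $q=0$. So $\arg\zeta$ crosses multiples of $\pi/2$ only with positive derivative. Let $\theta_0,\tilde\theta_0\in\{0,-\pi/2\}$ be the initial values of $\arg\zeta$ and $\arg\tilde\zeta$. By Lemma \ref{expansions}, both angles exceed their initial values for small $t$, and hence for all $t$. Thus $\arg\zeta$ runs from $\theta_0$ to $Z\pi-\tilde\theta_0$ and stays strictly between these values. It follows that $Z\ge0$, that $Z\ge1$ if $\theta_0=\tilde\theta_0=0$, and that $p$ has $Z$ zeros.

For the upper bound we use the barrier
$$B=(2X^2+p^2-1,\;2X)\;.$$
If $X=0$ then $p^2<1$ by \eqref{rel}. So $B$ avoids the closed positive horizontal half-axis, and $\arg B\in(0,2\pi)$. Since $\widetilde B(T-t)=RB(t)$, we get $Z(B)=2$. From \eqref{scale} and \eqref{poly},
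$$\big(\mu^3\det(\zeta,B)\big)'=6\mu^3p^2(4Xq-p)\;.$$
At a contact time $\zeta=rB$ with $r>0$, and $4Xq-p=r(6X^2+1-p^2)>0$ by \eqref{rel}. The zeros of $p$ are isolated, so $\mu^3\det(\zeta,B)$ is strictly increasing nearby. Lemmas \ref{expansions} and \ref{comp} give $\arg\zeta<\arg B$ on both halves. Hence $Z<2$.
\end{proof}
We will also need a pointwise bound.
\begin{proposition}\label{pq}
If $Z=1$, then at each $t\in(0,T)$ either $p^2\le\frac14$ or $q^2\le\frac19$.
\end{proposition}
\begin{proof}
Where $p'=0$, we have $pX=-q(1-p^2)$, $pY=q(2p^2-1)$ and $p''=-3(1-p^2)q'-3pX'$. Substituting \eqref{poly} gives
\begin{equation}\label{p2}
pp''=3(4p^2-1)\big(p^2+3q^2(1-p^2)\big)\;.
\end{equation}
Where $q'=0$, we have $2qY=p(1-q^2)$, $2qX=p(1-3q^2)$ and $q''=2(1-q^2)p'-4qY'$. This gives
\begin{equation}\label{q2}
qq''=2(9q^2-1)\big(q^2+p^2(1-q^2)\big)\;.
\end{equation}

We claim that each component $I$ of $\{p^2>\frac14\}$ reaches a singular orbit $S^2$. Suppose not. Since $p^2\to\frac14$ at a singular orbit $S^3$, the function $p^2$ tends to $\frac14$ at both ends of $I$. It therefore has a maximum in $I$, which exceeds $1$ by \eqref{p2}. So some component of $\{p^2>1\}$ has closure $[t_-,t_+]\subset I$. By \eqref{rel}, $X$ does not vanish on $[t_-,t_+]$. But $(p^2)'=-6X$ at both $t_-$ and $t_+$, so $(p^2)'$ has the same strict sign at these two points. This is impossible.

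In the same way, each component of $\{q^2>\frac19\}$ reaches a singular orbit $S^3$. Here we use \eqref{q2}, the limit $q^2\to\frac19$ at an orbit $S^2$, the fact that $Y\ne0$ where $q^2\ge1$, and $(q^2)'=-8Y$ where $q^2=1$.

Now suppose that both inequalities fail at $t_1$. After exchanging the halves if necessary, $\Psi$ closes on $S^2$ and $p\neq0$ on $(0,t_1]$, while $\widetilde\Psi$ closes on $S^3$ and $\tilde q\ne0$ on $(0,T-t_1]$. Then $\arg\zeta(t_1)<\pi/2$ and $\arg\tilde\zeta(T-t_1)<0$, contradicting $Z=1$.
\end{proof}

\section{The eigenvalue problem in the cohomogeneity one setting}
As in \cite[\S4]{SFb}, an invariant primitive $(1,1)$-form can be written as
$$\beta=f_1\,\omega_0+h\,(2\eta\wedge dt-\omega_1)=2\lambda h\,\eta^{se}\wedge dt+(\mu f_1w-hu)\cdot\omega^{se}\;.$$
Define $f_2$ by $f_1'=-2Xf_1-3f_2-6ph$. Using \eqref{frame}, \eqref{scale} and \eqref{e12}, we find
\begin{multline*}
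d\beta=-3f_2\,dt\wedge\omega_0-(h'+6Xh+2pf_1)\,dt\wedge\omega_1\\-3(qf_1+h)(dt\wedge\omega_3+\eta\wedge\omega_2)\;.
\end{multline*}
In particular, $f_1$, $f_2$, $h$ and $qf_1$ are bounded if $\beta$ is smooth on $M$. Since $d{*}\beta=-d\beta\wedge\omega$, the form $\beta$ is coclosed if and only if
\begin{equation}\label{coclosed}
(\mu^3h)'=-2\mu^3pf_1\;.
\end{equation}
Rescale the $L^2$ norm by a constant so that $\|\beta\|^2=\int_0^TV(f_1^2+3h^2)\,dt$. For any invariant $\beta\in\Omega^2_8$, coclosed or not, put
$$Q_\nu(\beta)=\int_0^TV\Big(9f_2^2+18(qf_1+h)^2-\nu(f_1^2+3h^2)\Big)dt\;.$$
If $\beta$ is coclosed, the associated bilinear form satisfies
$$Q_\nu(\beta,\hat\beta)=\langle d\beta,d\hat\beta\rangle-\nu\langle\beta,\hat\beta\rangle=\langle\Delta\beta-\nu\beta,\hat\beta\rangle$$
for all invariant $\hat\beta\in\Omega^2_8$. In general, the integrand of $Q_\nu(\beta,\hat\beta)$ equals
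\begin{multline}\label{parts}
-(3Vf_2\hat f_1)'+3V\hat f_1\Big(f_2'+3Yf_2-\frac\nu3f_1+6q(qf_1+h)\Big)\\+3V\hat h\Big(6(qf_1-pf_2)-(\nu-6)h\Big)\;.
\end{multline}
So every $\beta\in\E(\nu)^G$ solves \eqref{coclosed} and
\begin{equation}\label{ODE}
\begin{aligned}
f_1'&=-2Xf_1-3f_2-6ph\;,\\
f_2'&=-3Yf_2+\tfrac\nu3f_1-6q(qf_1+h)\;,\\
(\nu-6)h&=6(qf_1-pf_2)\;.
\end{aligned}
\end{equation}
This is the system of \cite[\S4]{SFb} in different variables. For $\nu\ne6$ we eliminate $h$ and write it as $f'=L_\nu f$, where $f=(f_1,f_2)$. If $f$ is a solution along $\Psi$, then $Rf(T-t)$ is a solution along $\widetilde\Psi$.

\subsection*{Solutions over a half}
\begin{lemma}\label{regular}
Let $\nu\ne6$. On any half, the solutions of $f'=L_\nu f$ which are bounded near $t=0$ form a line. It is spanned by a solution, which we call regular, such that as $t\to0$
$$(f_1,f_2/t)\to(9,\nu)\ \text{ on }\Psi_a\;,\qquad(f_1/t,f_2)\to(3,-2)\ \text{ on }\Psi_b\;.$$
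Thus $\arg f=\nu t/9+o(t)$ on $\Psi_a$, and $\arg f=-\pi/2+3t/2+o(t)$ on $\Psi_b$. The functions $h$ and $qf_1$ are also bounded near $0$.
\end{lemma}
\begin{proof}
Put $\kappa=6/(\nu-6)$. By Lemma \ref{expansions}, the rescaled vectors in the statement solve $t\xi'=(C+O(t^2))\xi$, where $C$ is, respectively,
$$\begin{pmatrix}-1-\kappa&\frac32\kappa\\[2pt]\frac13(\nu-2-2\kappa)&\kappa-3\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}\kappa-2&\frac32(\kappa-2)\\[2pt]-\frac23(1+\kappa)&-1-\kappa\end{pmatrix}.$$
These matrices annihilate $(9,\nu)$ and $(3,-2)$, and have traces $-4$ and $-3$. By the theory of regular singular points \cite[Ch.~4]{CL55}, one solution tends to the given null vector, and every independent solution grows like $t^{-4}$, respectively $t^{-3}$. For the latter, $f$ is unbounded.
\end{proof}
\begin{lemma}\label{upper}
For $6<\nu\le12$, the regular solution satisfies $\arg f<\arg n$.
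\end{lemma}
\begin{proof}
This holds for small $t$ by Lemmas \ref{regular} and \ref{expansions}. From \eqref{neq} and \eqref{ODE},
$$\big(V\det(f,n)\big)'=V\Big(\big(4-\tfrac\nu3+6q^2\big)f_1x_0+6h(qx_0-py_0)\Big)\;.$$
At a contact time $n=rf$, the right-hand side equals
$$rV\Big(\big(4-\tfrac\nu3+6q^2\big)f_1^2+(\nu-6)h^2\Big)\ge0\;.$$
Equality would force $qf_1=0$ and $h=0$, hence $qx_0=py_0=0$. This would give $\det(\bar w,n)=0$, contradicting \eqref{wn}. So Lemma \ref{comp} applies.
\end{proof}
\begin{proposition}\label{gap}
We have $\E(\nu)^G=0$ for $6<\nu\le12$.
\end{proposition}
\begin{proof}
Suppose that $\beta\in\E(\nu)^G$ is non-zero. Then $f$ is a non-trivial solution, bounded at both ends. After scaling, it is the regular solution along $\Psi$. For a suitable sign, $\tilde f(t)=\pm Rf(T-t)$ is a positive multiple of the regular solution along $\widetilde\Psi$.

We claim that $\arg\zeta<\arg f$. Since $6\det(\zeta,f)=-(\nu-6)h$, Equation \eqref{coclosed} reads
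$$\big(\mu^3\det(\zeta,f)\big)'=\tfrac13(\nu-6)\mu^3pf_1\;.$$
For small $t$ we have $pf_1>0$, and $\mu^3h\to0$ as $t\to0$. So the claim holds for small $t$. At a contact time $f=r\zeta$, either $pf_1>0$, or $p=f_1=0$ and $p'f_1'=9rq^2>0$. In both cases $pf_1>0$ on a punctured neighbourhood, and Lemma \ref{comp} proves the claim.

The same argument applies to $\tilde f$. Together with Lemma \ref{upper}, this gives $Z<Z(f)<Z(n)$. These are integers, so this contradicts \eqref{Zn}.
\end{proof}

\subsection*{The degenerate value $\nu=6$}
The degeneration of \eqref{ODE} is accounted for by the forms $\beta_\phi=\frac12\pi_8\,d(\phi\eta)$, where $\phi=\phi(t)$ and $\pi_8$ is the projection to $\Omega^2_8$. They are invariant instances of the forms $\pi_8\,dJd\psi$ studied in \cite[\S4]{MS10}. By \eqref{scale} and \eqref{e12},
$$d\eta=(3Y-2X)\,dt\wedge\eta+2p\,\omega_0-2X\omega_1-2\omega_3\;,$$
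so $\beta_\phi$ has components
\begin{equation}\label{gauge}
f=\phi\,\zeta\;,\qquad h=-\tfrac16\big(\phi'+(3Y-4X)\phi\big)\;.
\end{equation}
\begin{lemma}\label{gaugelemma}
Suppose that $\beta_\phi$ extends smoothly to $M$, and let $\hat\beta\in\Omega^2_8$ be invariant. Then $Q_6(\beta_\phi,\hat\beta)=0$. If $\hat\beta$ is coclosed, then also $\langle\beta_\phi,\hat\beta\rangle=0$.
\end{lemma}
\begin{proof}
By \eqref{poly}, the functions \eqref{gauge} solve \eqref{ODE} with $\nu=6$. The first claim now follows from \eqref{parts}, since $V\to0$ at both ends. If $\hat\beta$ is coclosed, then \eqref{coclosed} gives $V(f_1\hat f_1+3h\hat h)=-\frac12(V\hat h\phi)'$. The function $|\phi|=|f|/|\zeta|$ is bounded, so this integrates to zero.
\end{proof}
\begin{proposition}\label{count}
The space $\bigoplus_{0\le\nu\le6}\E(\nu)^G$ has dimension at most $Z$.
\end{proposition}
\begin{proof}
Otherwise it contains some $\beta\ne0$ for which $f_1$ vanishes at the zeros of $p$. Then $Q_6(\beta)\le0$, and $\phi=f_1/p$ is smooth on $(0,T)$. From \eqref{poly} and the definition of $f_2$,
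$$\Big(\frac{Vqf_1^2}{p}\Big)'=V\Big((2-6q^2)f_1^2+3q^2\phi^2-6q\phi f_2-12qf_1h\Big)\;.$$
The integrand of $Q_6(\beta)$ is therefore $9V(f_2-q\phi)^2-3(Vqf_1^2/p)'$. By Lemma \ref{expansions}, $Vq/p\to0$ at both ends. Hence
$$Q_6(\beta)=9\int_0^TV(f_2-q\phi)^2\,dt\;.$$
It follows that $f=\phi\zeta$. The definition of $f_2$ then forces $h$ to be given by \eqref{gauge}, so $\beta=\beta_\phi$. As $\beta$ is coclosed, Lemma \ref{gaugelemma} gives $\|\beta\|^2=0$, a contradiction.
\end{proof}
The forms $\beta_\phi$ also allow us to use test forms which are not coclosed.
\begin{lemma}\label{test}
If $Q_2(\beta)<0$ for some smooth invariant $\beta\in\Omega^2_8$, then $\E(\nu)^G\ne0$ for some $\nu\in[0,2)$.
\end{lemma}
\begin{proof}
The operator $D\alpha=(\pi_8d\alpha,d^*\alpha)$ on $1$-forms has injective symbol. Indeed, if $\pi_8(\xi\wedge\alpha)=0$, then $\xi\wedge\alpha+J\xi\wedge J\alpha$ is a multiple of $\omega$ of rank at most four, and so is zero. For $\xi\ne0$ and $\alpha\perp\xi$, this forces $\alpha=0$.

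We can thus write $(\beta,0)=(\beta_0,\psi)+D\alpha$, with all terms smooth and $D^*(\beta_0,\psi)=d^*\beta_0+d\psi=0$. By Hodge orthogonality, $d^*\beta_0=0$. After averaging over $G$, we may take $\beta_0$ and $\alpha$ invariant. Then $\pi_8d\alpha=\beta_\phi$ for some $\phi$, and Lemma \ref{gaugelemma} gives
$$Q_2(\beta)=Q_6(\beta)+4\|\beta\|^2=Q_2(\beta_0)+4\|\beta_\phi\|^2\;.$$
Hence $\langle\Delta\beta_0,\beta_0\rangle<2\|\beta_0\|^2$.

It remains to expand $\beta_0$ in the spaces $\E(\nu)^G$. For $\gamma\in\Omega^2_8$ one has $\Delta\gamma=\bar\Delta\gamma+(Jd^*\gamma)\lrcorner\rho$, where $\bar\Delta$ is a self-adjoint Laplace-type operator on $\Omega^2_8$ \cite[\S3]{MS10}. So $d^*e^{-s\bar\Delta}\beta_0$ solves a linear parabolic equation with zero initial value, and vanishes for all $s$. Every $\bar\Delta$-eigencomponent of $\beta_0$ is therefore coclosed, and lies in some $\E(\nu)^G$. One of the non-zero components has $\nu<2$.
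\end{proof}

\section{Classification of the complete solutions}
We now apply the case $\nu=12$ of \eqref{ODE} to the derivative of a family of halves.

\subsection*{Varying the parameter}
Consider the coframe $\alpha_1=\langle dw,x\rangle$, $\alpha_2=\langle dw,y\rangle$, $\alpha_3=\langle dx,y\rangle$ on $\N$. It takes the values $(-2p,-3q,-1)$ on the generator of the flow \eqref{frame}. This generator therefore spans the kernel of the $\R^2$-valued form
$$\varepsilon=(\alpha_1-2p\alpha_3,\;\alpha_2-3q\alpha_3)\;.$$
A tangent vector $\delta$ with $\alpha_3(\delta)=0$ and $\varepsilon(\delta)=f$ satisfies $\delta w=f_1x+f_2y$, $\delta x=f_1w$ and $\delta y=f_2w$. Since $V=\lambda^3y_1^2$, we obtain
\begin{equation}\label{delta}
\begin{gathered}
\delta p=Xf_1+(1-p^2)f_2\;,\qquad\delta q=-(1-q^2)f_1+Yf_2\;,\\
\delta\log\lambda=-qf_1\;,\qquad\delta\log y_1=pf_2\;,\qquad\delta\log V=\det(m,f)\;.
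\end{gathered}
\end{equation}
\begin{lemma}\label{jacobi}
Let $\Psi_s$ be either family of halves. Then $f=\varepsilon(\partial_s\Psi_s)$ is a positive multiple of the regular solution for $\nu=12$. It satisfies
$$\arg m<\arg f<\arg n\;.$$
\end{lemma}
\begin{proof}
Put $k=\alpha_3(\partial_s\Psi_s)$ and $\delta=\partial_s+k\partial_t$. Then $\alpha_3(\delta)=0$, $\varepsilon(\delta)=f$ and $[\partial_t,\delta]=k'\partial_t$. Applying the last identity to $x$ and $y$, and using \eqref{frame}, we get
$$k'=3qf_1-2pf_2\;,\quad f_1'+2\delta p+f_2=-2pk'\;,\quad f_2'+3\delta q-f_1=-3qk'\;.$$
With \eqref{delta}, these give $f'=L_{12}f$ and $(kV)'=-\partial_sV$.

By Appendix \ref{app}, $kV=\langle\partial_su,v\rangle$ vanishes at $t=0$. On $\Psi_a$ we have $V\sim\frac92a^2t^3$, so $k\sim-t/(2a)$. Hence $\delta\log\lambda\to-1/(2a)$ and $\delta\log y_1\to1/a$. By \eqref{delta}, $(f_1,f_2/t)\to(9,12)/(6a)$. On $\Psi_b$ we have $V\sim4b^3t^2$, so $k\sim-t/b$. Hence $\delta\log\lambda\to1/b$ and $\delta\log y_1\to-1/b$, and $(f_1/t,f_2)\to(3,-2)/b$. This proves the first claim.

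The upper bound on $\arg f$ is Lemma \ref{upper}. The lower bound holds for small $t$ by Lemmas \ref{regular} and \ref{expansions}. From \eqref{poly} we compute $L_{12}m-m'=(2Xp-3q,\;2p+3Yq)$. So at a contact time $f=rm$,
$$\det(m,f)'=r\det(m,L_{12}m-m')=r(4p^2+9q^2+6p^2q^2)>0\;,$$
and Lemma \ref{comp} applies.
\end{proof}

\subsection*{Matching along maximal volume orbits}
Let $\V=\{2X+3Y=0\}\subset\N$ be the space of maximal volume orbits (cf.\ \cite[\S5]{FH17}), and let $\V^*=\V\setminus\{\zeta=0\}$. By \eqref{poly},
$$(2X+3Y)'=-5-2X^2-3Y^2-4p^2-9q^2-6p^2q^2<0\;.$$
So $\V$ is a surface transverse to the flow. In particular, $\varepsilon$ restricts to a coframe on $\V$, and $T_s$ is smooth in $s$.

On $\V$ we have $X=-\frac35pq$ and $Y=\frac25pq$. Writing $S=p^2q^2$, Equations \eqref{rel} and \eqref{row} and the condition $w_0>0$ give
\begin{equation}\label{region}
S<\tfrac{25}6\;,\qquad p^2<1+\tfrac9{25}S<\tfrac52\;,\qquad q^2<1+\tfrac4{25}S<\tfrac53\;.
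\end{equation}
Let $\vartheta$ be the polar angle of
$$(\hat p,\hat q)=\Big(p\sqrt{1-\tfrac9{25}q^2},\;q\sqrt{1-\tfrac4{25}p^2}\Big)\;.$$
\begin{lemma}\label{coords}
The map $(\log V,\vartheta):\V^*\to(0,\infty)\times\R/2\pi\mathbb Z$ is a diffeomorphism. The involutions $\tau_1$ and $\tau_2$ act by $\vartheta\mapsto-\vartheta$ and $\vartheta\mapsto\pi-\vartheta$.
\end{lemma}
\begin{proof}
By \eqref{rel} and \eqref{row}, a point of $\V$ is recovered smoothly from $(p,q)$. Conversely, given $(p,q)$ satisfying \eqref{region}, Equation \eqref{rel} defines orthonormal rows $y_1(p,X,1)$ and $\lambda(q,-1,Y)$, and \eqref{row} completes them to a point of $\V$. So $(p,q)$ identifies $\V$ with the region \eqref{region}.

We claim that $(\hat p,\hat q)$ maps this region diffeomorphically onto $(-1,1)^2$. Its Jacobian is a positive multiple of $25-4p^2-9q^2$, which is positive. To invert it, note that $p^2=\hat p^2+\frac9{25}S$ and $q^2=\hat q^2+\frac4{25}S$, where $S$ is a root of
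$$\big(\hat p^2+\tfrac9{25}S\big)\big(\hat q^2+\tfrac4{25}S\big)-S\;.$$
For $(\hat p,\hat q)\in(-1,1)^2$, this convex quadratic is non-negative at $0$ and negative at $\frac{25}6$. It therefore has exactly one root in $[0,\frac{25}6)$, which proves the claim.

Finally, $V^{-2}=(1-\hat p^2)^2(1-\hat q^2)^3$ by \eqref{rel}. Along each open ray in the square, $V$ increases from $1$ to $\infty$ with positive derivative. The action of the $\tau_i$ is clear.
\end{proof}
\begin{proposition}\label{unique}
The manifold $M$ is determined up to isometry by its pair of singular orbits and the integer $Z$.
\end{proposition}
\begin{proof}
Since $V'=0$ on $\V$, Equation \eqref{delta} gives $d\log V=\det(m,\varepsilon)$ there. Put $\sigma=\det(\varepsilon,n)$. By \eqref{row} and \eqref{region},
\begin{equation}\label{mn}
\det(m,n)=\mu\Big(2p^2\big(1-\tfrac35q^2\big)+3q^2\big(1-\tfrac25p^2\big)\Big)>0\quad\text{on }\V^*\;.
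\end{equation}
So $d\log V$ and $\sigma$ form a coframe on $\V^*$, and we can write
$$d\vartheta=j\,d\log V+l\,\sigma\;.$$
By Lemma \ref{coords}, the function $l$ never vanishes and $\V^*$ is connected. Hence $l$ has constant sign. Pull-back by $\tau_1$ multiplies both $\varepsilon$ and $n$ by $-R$, and pull-back by $\tau_2$ multiplies both by $R$. Thus $\tau_i^*\sigma=-\sigma$, and therefore
\begin{equation}\label{odd}
j\circ\tau_i=-j\;.
\end{equation}

For either family of halves, consider the curve $\gamma(s)=\Psi_s(T_s)$ in $\V^*$. It satisfies $\varepsilon(\dot\gamma)=f(T_s)$, with $f$ as in Lemma \ref{jacobi}. By that lemma and \eqref{wn}, $0<\arg n-\arg m<3\pi/2$. At $T_s$, Equation \eqref{mn} improves this to $\arg n-\arg m<\pi$. As $\arg f$ lies strictly between these two angles, we conclude that
\begin{equation}\label{mono}
d\log V(\dot\gamma)>0\;,\qquad\sigma(\dot\gamma)>0\;.
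\end{equation}
In particular, we may parametrise each family by $r=\log V(T_s)$, which ranges over an interval. We lift $\vartheta\circ\gamma$ to $\R$ by requiring it to lie within $\pi/2$ of $\arg\zeta(T_s)$. This lift is continuous, because $t\zeta$ extends to $t=0$ as a continuous nowhere vanishing function of $(t,s)$.

Now fix a pair of singular orbits. Let $\gamma_1$ and $\gamma_2$ be the curves of the corresponding families, which may coincide. On the interval where both are defined, set
$$\Phi(r)=\vartheta(\gamma_1(r))+\vartheta(\gamma_2(r))\;.$$
Whenever $\Phi(r)\in\pi\mathbb Z$, Lemma \ref{coords} shows that $\gamma_2(r)=\tau_i\gamma_1(r)$ for some $i$. By \eqref{odd}, at such a point
$$\frac{d\Phi}{dr}=l(\gamma_1)\,\sigma(\dot\gamma_1)+l(\gamma_2)\,\sigma(\dot\gamma_2)\;.$$
By \eqref{mono}, this is non-zero and has the sign of $l$. So $\Phi$ crosses every level in $\pi\mathbb Z$ in the same direction, and attains each at most once.

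By Theorem \ref{FHthm} and the definition of $Z$, the maximal volume orbit of $M$ gives a solution of $\Phi(r)=Z\pi$. This determines $r$, and hence $\Psi$. Finally, $M$ is the metric completion of its principal part.
\end{proof}
\begin{theorem}\label{classification}
Up to isometry, the closed simply connected nearly Kähler six-manifolds of cohomogeneity one are the following five:
\begin{center}
\begin{tabular}{c|c|c}
singular orbits&$Z=0$&$Z=1$\\\hline
$S^2,\ S^2$&none&homogeneous $\CP^3$\\
$S^2,\ S^3$&round $S^6$&inhomogeneous $S^6$\\
$S^3,\ S^3$&homogeneous $S^3\times S^3$&inhomogeneous $S^3\times S^3$
\end{tabular}
\end{center}
In particular, $S^2\times S^4$ has no nearly Kähler structure of cohomogeneity one.
\end{theorem}
\begin{proof}
Propositions \ref{Zbound} and \ref{unique} allow at most one manifold in the first row and two in each of the others. Theorem \ref{FHthm}(iii) provides that many.

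It remains to identify the columns. The homogeneous $S^3\times S^3$ has $\lambda=1$ and $\mu=\frac2{\sqrt3}\sin(\sqrt3t)$, while the round $S^6$ has $\lambda=\frac32\cos t$ and $\mu=3\sin t\cos t$ \cite[\S3]{FH17}. By \eqref{rel} and \eqref{scale}, $p^2=\frac14$ in the first case and $p^2=1/(4\cos^2t)$ in the second. So both have $Z=0$.
\end{proof}

\section{Index of the inhomogeneous $S^3\times S^3$ and $S^6$}
In this section $M$ is one of the two inhomogeneous examples, so $Z=1$. We order the halves so that $\widetilde\Psi$ closes on $S^3$. To find an eigenvalue below $2$, we use the barrier
$$z=(6Xp+9q,\;6Yq-4p)\;.$$
It is modelled on the operator that lowers the degree of a Legendre function from two to one.
\begin{lemma}\label{zero}
The first component of the regular solution of $f'=L_2f$ along $\Psi$ vanishes at some $t_1\in(0,T)$.
\end{lemma}
\begin{proof}
By Proposition \ref{pq},
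$$K=\det(z,\zeta)=4p^2+9q^2-6p^2q^2>0\;.$$
So $z$ never vanishes, and $0<\arg\zeta-\arg z<\pi$ on both halves. Since $\tilde z(T-t)=\pm Rz(t)$, we get $Z(z)=Z-1=0$. Lemma \ref{expansions} then gives
\begin{equation}\label{zend}
\arg z(T-t)=-\arg\tilde z(t)=\tfrac\pi2+\tfrac94t+o(t)\;.
\end{equation}

We claim that $\arg z<\arg f$. This holds for small $t$ by Lemmas \ref{regular} and \ref{expansions}. From \eqref{poly} and \eqref{ODE},
\begin{align*}
z_1'&=-4Xz_1-3z_2-12p\,(p^2+3q^2-3Xpq)\;,\\
z_2'&=-(2X+3Y)z_2+\tfrac23z_1-6q\,(2p^2+3q^2+6Ypq)\;,\\
L_2z&=\big(-2Xz_1-3z_2+9pK,\ -3Yz_2+\tfrac23z_1-6q^2z_1+9qK\big)\;.
\end{align*}
Therefore
\begin{align*}
\tfrac13\det(z,L_2z-z')={}&3K^2+4qz_1(p^2-3q^2+3p^2q^2)-4pz_2(p^2+3q^2-3Xpq)\\
={}&8(3Ypq-p^2-3q^2)^2+56p^4+63q^4+252p^2q^2+36p^4q^4\\
&-\big(120p^4q^2+144p^2q^4\big)\;.
\end{align*}
If $p^2\le\frac14$, the last bracket is at most $30p^2q^2+36q^4$. If $q^2\le\frac19$, it is at most $\frac{40}3p^4+16p^2q^2$. By Proposition \ref{pq}, the whole expression is positive on $(0,T)$.

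At a contact time $f=rz$ we have $\det(z,f)'=r\det(z,L_2z-z')>0$. So Lemma \ref{comp} proves the claim. By \eqref{zend}, $\arg f$ takes the value $\pi/2$ in $(0,T)$.
\end{proof}
\begin{proposition}\label{low}
There exists $\nu\in(0,2)$ with $\E(\nu)^G\ne0$.
\end{proposition}
\begin{proof}
Let $\beta_*$ be given by the solution $(f_1,h)$ of Lemma \ref{zero} on $(0,t_1]$, and by zero on $(t_1,T)$. Its component $f_1$ is locally Lipschitz and its component $h$ is bounded. By \eqref{parts}, $Q_2(\beta_*)=0$, and
$$Q_2(\beta_*,\hat\beta)=-3(Vf_2\hat f_1)(t_1)$$
for every smooth invariant $\hat\beta$ supported in $(0,T)$. Since $f_2(t_1)\ne0$, we can choose $\hat\beta$ so that $Q_2(\beta_*+\hat\beta)<0$.

Multiply $\beta_*+\hat\beta$ by a cut-off function $\chi$ which vanishes on $(0,\epsilon)$, equals one on $(2\epsilon,T)$, and has $|\chi'|\le2/\epsilon$. This replaces $f_2$ by $\chi f_2-\frac13\chi'f_1$. The functions $f_1$, $f_2$, $h$ and $qf_1$ are bounded and $V=O(t^2)$, so $Q_2$ changes by $O(\epsilon)$. Next mollify, so that $f_1$ is approximated in $H^1$ and $h$ in $L^2$. The result is a smooth invariant form, compactly supported in the principal part, on which $Q_2$ is negative.

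Lemma \ref{test} now gives an eigenvalue in $[0,2)$. It is non-zero because $b_2(M)=0$.
\end{proof}
We can now assemble the main result.
\begin{theorem}\label{main}
On the inhomogeneous nearly Kähler $S^3\times S^3$ and $S^6$, the space $\bigoplus_{0\le\nu\le12}\E(\nu)^G$ is one-dimensional, with eigenvalue in $(0,2)$. The $G$-invariant part of the Hitchin index equals $1$ in both cases. The $G$-invariant part of the Einstein co-index equals $5$ on $S^3\times S^3$ and $3$ on $S^6$. There are no non-zero $G$-invariant infinitesimal nearly Kähler or Einstein deformations.
\end{theorem}
\begin{proof}
We have $Z=1$ by Theorem \ref{classification}. The first statement follows from Propositions \ref{gap}, \ref{count} and \ref{low}, and it gives the Hitchin index.

The isomorphisms behind \eqref{coindex}, and those describing the deformation spaces, are built from $d$, the Hodge star and the $\SU(3)$-structure. They are therefore $G$-equivariant. Harmonic forms are invariant, since $G$ is connected. So the invariant part of the co-index is $b_2+b_3+3$, which equals $5$ on $S^3\times S^3$ and $3$ on $S^6$. The last statement holds because $\E(2)^G=\E(6)^G=\E(12)^G=0$.
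\end{proof}

\section{Outlook}
Theorem \ref{main} shows that invariant tensors cannot improve our lower bounds, and Theorem \ref{classification} shows that there are no further simply connected examples of cohomogeneity one to consider. Our methods do not apply to eigenforms in non-trivial representations of $G$. Thus we obtain no upper bound on the full indices, and no rigidity statement without symmetry.
\begin{question}
On the two inhomogeneous examples, is every element of $\E(\nu)$ with $\nu\le12$ invariant under $G$?
\end{question}
If so, the bounds of Theorem \ref{main} are the full indices, and both Einstein metrics are rigid.

\appendix
\section{Expansions at the singular orbits}\label{app}
The functions $\lambda$, $u$ and $v$ of a half are smooth up to $t=0$. We use only the following leading terms from \cite{FH17} (see also \cite[App.~A]{SFb}), where the signs hold for small $t>0$:
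\begin{align*}
\Psi_a:&\quad\lambda=\tfrac32t+O(t^3),&\mu&=\sqrt3\,at+O(t^3),&v(0)&=0,&w_1&>0\;;\\
\Psi_b:&\quad\lambda=b+O(t^2),&\mu&=2bt+O(t^3),&u(0)&=0,&w_2&<0\;.
\end{align*}
\begin{lemma}\label{expansions}
We have
\begin{align*}
(tp,\,q,\,tX,\,tY)&=\big(\tfrac12,\tfrac13,\tfrac12,\tfrac23\big)+O(t^2)\quad\text{on }\Psi_a\;,\\
(p,\,tq,\,tX,\,tY)&=\big(\tfrac12,-\tfrac13,\tfrac12,\tfrac13\big)+O(t^2)\quad\text{on }\Psi_b\;.
\end{align*}
Up to $O(t^2)$, the angles of the curves used above are
$$\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccccc}
&\zeta&m&\bar w&n&B&z\\\hline
\Psi_a&\frac23t&t&0&2t&\frac43t&-\frac49t\\
\Psi_b&-\frac\pi2+\frac32t&-\frac\pi2+t&-\frac\pi2&-\frac\pi2+3t&2t&-\frac\pi2-\frac94t
\end{array}$$
\end{lemma}
\begin{proof}
Equation \eqref{scale} gives $X$ and $Y$. Then \eqref{rel} and the stated signs give $p$ on $\Psi_a$ and $q$ on $\Psi_b$. The remaining function is determined by $pq=Y-X$. The table follows by substitution, using \eqref{row} for $n$.
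\end{proof}
Lemma \ref{jacobi} differentiates these expansions in the parameter. We include the standard argument that justifies this.
\begin{lemma}
For either family $\Psi_s$, the functions $\lambda$, $u$, $v$ and $\mu/t$ are jointly smooth in $(t,s)$ up to $t=0$.
\end{lemma}
\begin{proof}
After a smooth change of variables, the halves are obtained in \cite[\S4, Thm.~4.7]{FH17} as the smooth solutions of problems of the form
$$t\xi'=F(t,\xi,s)\;,\qquad\xi(0)=\xi_0(s)\;.$$
Here $F$ and $\xi_0$ are smooth, and $\partial_\xi F(0,\xi_0,s)$ has no positive integer eigenvalue. So the Taylor polynomial $\xi_N$ of degree $N$ is determined recursively, and is smooth in $s$.

Write $\xi=\xi_N+t^N\hat\xi$. Then $t\hat\xi'+N\hat\xi=\hat F(t,\hat\xi,s)$, where $\hat F$ is smooth, $\hat F(0,0,s)=0$ and $\partial_{\hat\xi}\hat F=\partial_\xi F$. Equivalently,
$$\hat\xi(t)=\int_0^1r^{N-1}\hat F\big(rt,\hat\xi(rt),s\big)\,dr\;.$$
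For $N$ large and $\epsilon$ small, the right-hand side is a contraction of the unit ball of $C^0[0,\epsilon]$, locally uniformly in $s$. It depends smoothly on $(\hat\xi,s)$, so its fixed point is smooth in $s$. The equation then bounds all the derivatives $(t\partial_t)^i\partial_s^j\hat\xi$. As $N$ is arbitrarily large, $\xi$ is jointly smooth up to $t=0$. The claim for $\mu/t$ follows from $\mu^2=v_1$.
\end{proof}

\end{document}
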